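# Recognizing visibility graphs of simple polygons and terrains is ∃ℝ-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether a graph is the visibility graph of a simple polygon is complete for the existential theory of the reals. The same holds for terrains and for staircase, orthogonal, monotone and star-shaped polygons, whether or not the boundary order is given. We also show that some of these graphs need doubly exponential integer coordinates, and that no sentence of monadic second-order logic characterizes the visibility graphs of polygons or of terrains.

## 1. Introduction

Two vertices of a simple polygon $P$ *see* each other if the segment between them lies in $P$. We call this the *closed convention*. In the *open convention*, the segment must be an edge of $P$ or have its relative interior in the interior of $P$. The conventions agree in *general position*, that is, when no three vertices are collinear. Our results hold under either convention, whether or not general position is required. The *visibility graph* joins the vertices that see each other.

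A *terrain* is a polygonal chain whose vertices have strictly increasing abscissae. Two of its vertices see each other if all vertices between them lie strictly below their segment. A *staircase polygon* is bounded by a vertical and a horizontal edge meeting at its lower left corner, and by a path of alternately rightward and downward edges.

The class ∃ℝ consists of the problems that reduce in polynomial time to deciding existential sentences over the reals. It satisfies NP ⊆ ∃ℝ ⊆ PSPACE.

### Previous results

Recognizing and characterizing visibility graphs of simple polygons have been open problems since the 1980s. See the survey [15], and [21] for a statement of their status in October 2026.

- Recognition is in ∃ℝ, and hence in PSPACE (Everett [11]). Neither NP-hardness nor membership in NP was known [15, 17].
- Ghosh [14] gave necessary conditions, and Streinu [25] showed that they are insufficient. Polynomial algorithms exist for spiral polygons [12], towers [7] and the relaxation to pseudo-polygons [3].
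- ∃ℝ-completeness was known for point visibility graphs [5], for polygons with holes [17, 4], and when both the internal and the external visibility graph are prescribed [4].
- Some visibility graphs require a grid of exponential size (Lin and Skiena [18]).
- Terrain visibility graphs satisfy two conditions, the X-property and the bar-property [1, 10]. Ameer et al. [2] showed that these are insufficient. Froese and Renken [13] name characterization and polynomial-time recognition as the most prominent open questions about this class; see also [22].

### New results

**Theorem 1.** There is a polynomial-time algorithm that maps an existential sentence over the reals to a graph $H$ with a distinguished vertex $o$, such that:

- if the sentence is true, then $H$ is the visibility graph of a staircase polygon in general position, and $H-o$ is the visibility graph of a terrain;
- if it is false, then $H$ is not the visibility graph of any simple polygon, and $H-o$ is not the visibility graph of any terrain.

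Visibility graph recognition is ∃ℝ-complete for simple polygons, for terrains, and for staircase, orthogonal, monotone and star-shaped polygons. This remains true if the boundary order is part of the input.

In particular, these problems are NP-hard, and they are in NP only if NP = ∃ℝ. The next two results are unconditional.

**Theorem 2.** For infinitely many $N$, there is an $N$-vertex visibility graph of a simple polygon such that every polygon realizing it with vertices in $\{0,\dots,M\}^2$ has $M\ge 2^{2^{\Omega(N)}}$. The same holds for terrains.

For polygons in general position this is tight, because every order type of $N$ points in general position can be realized on a grid of size $2^{2^{O(N)}}$ [16].

**Theorem 3.** Neither the visibility graphs of simple polygons nor those of terrains are definable in monadic second-order logic (MSO, with quantification over vertices and vertex sets). This remains true if the boundary order is part of the structure.

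Thus no finite list of first-order conditions, such as the X-property and the bar-property, characterizes either class.

### Method

Ameer et al. [2] found a seven-vertex graph that forces a polynomial inequality on the abscissae of a terrain. We build on their idea of constraining only the abscissae. Their graph is an instance of a general operation, which we call the *join*, that superimposes two terrains as seen from one new vertex. Using joins, we impose arbitrarily many comparisons between cross-ratios without imposing anything else (Sections 2–4). Section 5 forces the vertex order and passes to polygons, using the relation between terrains, staircases and convex fans due to Colley [6] and Silva [24].

## 2. Terrains and joins

An *ordered graph* has a linear order on its vertices. A *realization* of an ordered graph $G$ is a terrain in general position with visibility graph $G$ and with the vertices in the given order. Let $X(G)$ be the set of abscissa vectors of realizations of $G$.

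A *block* is a set of consecutive vertices. Restricting a realization to a block $W$ gives a realization of $G[W]$.

Write $x(v)$ for the abscissa of $v$, and $s(v,w)=s_v(w)$ for the slope of the line $vw$. Functions of one argument are applied to tuples entry by entry. For tuples $a,b$, the notation $a<z<b$ refers to all their entries. We put
$$\psi_z(t)=\frac1{z-t}.$$
This function increases on each side of $z$.

The definition of terrain visibility gives the following rule:
$$\text{if } u<v<w \text{ and } v \text{ sees } u \text{ and } w,\text{ then}\quad u \text{ sees } w\iff s(u,v)<s(v,w). \tag{1}$$

In the *closed convention* for terrains, intermediate vertices may also lie on the segment of sight.

**Lemma 4.** If a terrain has visibility graph $G$ in the usual or in the closed convention, then its abscissa vector belongs to $X(G)$.

*Proof.* Add $-\varepsilon x^2$ to all heights in the usual convention, and $+\varepsilon x^2$ in the closed one. For small $\varepsilon>0$, non-collinear triples keep their orientation. The middle point of a collinear triple moves above the segment in the first case and below it in the second. ∎

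**Lemma 5.**

(a) Let $(a_1,\dots,a_k)\in X(G)$, and let $\varphi$ be a Möbius map that is finite and increasing on $[a_1,a_k]$. Then $\varphi(a)\in X(G)$.

(b) In a realization of $G$, let $W$ be a block immediately before or after a vertex $v$ that sees all of $W$. Then $s_v$ increases along $W$, and $s_v(W)\in X(G[W])$.

*Proof.* The visibility graph of a terrain is determined by the vertex order and the orientations of triples.

(a) Write $\varphi(t)=(\alpha t+\beta)/(\gamma t+\delta)$ with positive denominator on $[a_1,a_k]$. Apply $(x,y)\mapsto(\varphi(x),y/(\gamma x+\delta))$. In homogeneous coordinates, $(1,x,y)$ goes to a positive multiple of $(\gamma x+\delta,\alpha x+\beta,y)$. This linear map has determinant $\alpha\delta-\beta\gamma>0$, so orientations are preserved.

(b) Let $w<w'$ be in $W$. The one nearer to $v$ lies below the segment from $v$ to the other. On either side of $v$, this says $s_v(w)<s_v(w')$.

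Put $v$ at the origin, let $\sigma$ be the sign of the abscissae of $W$, and apply $(x,y)\mapsto(y/x,1/|x|)$ to $W$. Then $(1,x,y)$ goes to a positive multiple of $(\sigma x,\sigma y,1)$. This linear map has determinant $1$. ∎

A *shuffle* of ordered graphs $L$ and $R$ is a linear order $\pi$ on $V(L)\sqcup V(R)$ that extends both vertex orders.

**Definition.** The *join* $L\bowtie_\pi R$ consists of $L$, a new vertex $v$, and $R$, in this order. The graphs $L$ and $R$ keep their edges. The *centre* $v$ is adjacent to all other vertices. A vertex $l\in L$ is adjacent to $r\in R$ exactly when $l$ precedes $r$ in $\pi$.

**Lemma 6.** Let $J=L\bowtie_\pi R$ have centre $v$.

(a) In every realization of $J$, the slopes $s_v$ order $V(L)\cup V(R)$ according to $\pi$. Moreover, $s_v(L)\in X(L)$ and $s_v(R)\in X(R)$.

(b) Let $a\in X(L)$, $b\in X(R)$ and $a<z<b$. Suppose that, for some $\lambda>0$ and $\mu\in\mathbb R$, the numbers $\lambda\psi_z(a_i)+\mu$ and $\psi_z(b_j)$ are distinct and ordered according to $\pi$. Then $(a,z,b)\in X(J)$.

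(c) Let $a\in X(L)$ and $b\in X(R)$. Suppose that the numbers $a_i$ and $b_j$ themselves are distinct and ordered according to $\pi$. Then some vector in $X(J)$ restricts to $b$ on $R$, and some vector in $X(J)$ restricts to $a$ on $L$.

*Proof.* Part (a) follows from (1), general position and Lemma 5(b).

(b) Take realizations $(a_i,y_i)_i$ of $L$ and $(b_j,y'_j)_j$ of $R$. Place $v$ at $(z,0)$ and the other vertices at
$$\bigl(a_i,\,-\lambda-\mu(z-a_i)+\varepsilon y_i\bigr),\qquad \bigl(b_j,\,-1+\varepsilon y'_j\bigr).$$
For $\varepsilon>0$, the two sides still realize $L$ and $R$. As $\varepsilon\to0$, their slopes from $v$ tend to $\lambda\psi_z(a_i)+\mu$ and $\psi_z(b_j)$. So for small $\varepsilon$ the slopes are ordered according to $\pi$. In particular, they increase along $L$ and along $R$, so $v$ sees every vertex. By (1), the edges between $L$ and $R$ are those of $J$. Apply Lemma 4.

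(c) For parameters $z,\mu$, put
$$\varphi(t)=z-\frac1{\psi_z(t)-\mu},\qquad\text{so that}\qquad \psi_z(\varphi(t))=\psi_z(t)-\mu.$$

First take $z$ below all entries of $a$ and $b$, and take $\mu<\min_i\psi_z(a_i)$. On the interval spanned by $a$, the map $\varphi$ is finite, increasing and less than $z$. By Lemma 5(a), $\varphi(a)\in X(L)$. Part (b), with parameters $1$ and $\mu$, gives $(\varphi(a),z,b)\in X(J)$.

Next take $z$ above all entries, and take $\mu>\max_j\psi_z(b_j)$. On the interval spanned by $b$, the map $\varphi$ is finite, increasing and greater than $z$. Part (b), with parameters $1$ and $-\mu$, gives $(a,z,\varphi(b))\in X(J)$. ∎

## 3. Comparing cross-ratios

For an increasing quadruple $a$ of reals, define the cross-ratio
$$c(a)=\frac{(a_2-a_1)(a_4-a_3)}{(a_3-a_2)(a_4-a_1)}.$$
It is invariant under Möbius maps. Differentiating $\log c$ shows that $c$ is strictly decreasing in $a_1,a_3$ and strictly increasing in $a_2,a_4$.

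Write $a\prec b$ if
$$b_1<a_1<a_2<b_2<b_3<a_3<a_4<b_4.$$
We use this notation in any linear order. Moving linearly from $a$ to $b$ shows that
$$a\prec b\ \Longrightarrow\ c(a)<c(b). \tag{2}$$

Let $Q=(Q_1,Q_2,Q_3,Q_4)$ be terrain vertices in left-to-right order, not necessarily consecutive. Put $m_{ij}=s(Q_i,Q_j)$. Call $Q$ a *positive zigzag* if $m_{23}<\min(m_{12},m_{34})$, and a *negative zigzag* if $m_{23}>\max(m_{12},m_{34})$.

The key geometric fact is that looking at a zigzag from the side changes its cross-ratio in a known direction.

**Lemma 7.** Suppose that $v$ sees all four vertices of a zigzag $Q$. If $v$ lies to the left of $Q$, then
$$c(s_v(Q))-c(x(Q))$$
is nonzero and has the sign of $Q$. If $v$ lies to the right of $Q$, it has the opposite sign.

*Proof.* Put $v$ at the origin, and write $Q_i=(x_i,y_i)$ and $s_i=y_i/x_i$. As in Lemma 5(b), $s_1<\dots<s_4$. For $i<j$, write the line $Q_iQ_j$ as $y=m_{ij}x-h_{ij}$. Then
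$$s_j-s_i=h_{ij}\Bigl(\frac1{x_i}-\frac1{x_j}\Bigr).$$
The factor in parentheses is positive, so $h_{ij}>0$. Summing over consecutive pairs shows that $h_{14}$ is a weighted average of $h_{12},h_{23},h_{34}$. Substituting into $c$ gives
$$\frac{c(s_v(Q))}{c(x(Q))}=\frac{h_{12}h_{34}}{h_{23}h_{14}}. \tag{3}$$
We also have
$$h_{12}-h_{23}=(m_{12}-m_{23})x_2,\qquad h_{34}-h_{23}=(m_{34}-m_{23})x_3.$$

If the sign of $Q$ equals the sign of the $x_i$, then $h_{23}<\min(h_{12},h_{34})$. Hence $h_{14}\le\max(h_{12},h_{34})$, and (3) exceeds $1$. Otherwise $h_{23}>\max(h_{12},h_{34})$. Hence $h_{14}\ge\min(h_{12},h_{34})$, and (3) is less than $1$. ∎

Let $Z^+$ be the ordered path $1,2,3,4$ with the extra edge $24$. Let $Z^-$ be the same path with the extra edge $13$. By (1), every realization of $Z^+$ is a positive zigzag, and every realization of $Z^-$ is a negative one. The heights $(0,1,0,1)$ and $(1,0,1,0)$ show that $X(Z^+)$ and $X(Z^-)$ contain all increasing quadruples.

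We define two *comparators*. Each has nine vertices: a quadruple $A$, a centre $p$ and a quadruple $B$.

- $K^<$ is the join of two copies $A,B$ of $Z^-$ along the shuffle $A\prec B$.
- $K^>$ is the join of two copies $A,B$ of $Z^+$ along the shuffle $B\prec A$.

For an increasing quadruple $a$ and $z\notin[a_1,a_4]$, put
$$\rho_z(a)=\frac{\psi_z(a_4)-\psi_z(a_3)}{\psi_z(a_3)-\psi_z(a_1)}=\frac{(a_4-a_3)(z-a_1)}{(a_3-a_1)(z-a_4)}.$$

**Lemma 8.**

(a) If $(a,z,b)\in X(K^<)$, then $c(a)<c(b)$. If $(a,z,b)\in X(K^>)$, then $c(a)>c(b)$.

(b) Let $a,b$ be increasing quadruples such that
$$a<z_0<z_1<b,\qquad \rho_{z_0}(a)>\rho_{z_0}(b),\qquad \rho_{z_1}(a)<\rho_{z_1}(b). \tag{4}$$
If $c(a)<c(b)$, then $(a,z,b)$ lies in the closure of $X(K^<)$ for some $z\in(z_0,z_1)$. If $c(a)>c(b)$, the same holds with $K^>$.

*Proof.* (a) In a realization of $K^<$, both $A$ and $B$ are negative zigzags, and $p$ lies between them. Lemmas 7 and 6(a), together with (2), give
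$$c(a)<c(s_p(A))<c(s_p(B))<c(b).$$
For $K^>$, all three inequalities are reversed.

(b) By continuity, $\rho_z(a)=\rho_z(b)$ for some $z\in(z_0,z_1)$. So there are $\lambda>0$ and $\mu$ such that the increasing quadruples
$$\alpha=\lambda\psi_z(a)+\mu,\qquad \beta=\psi_z(b)$$
agree in positions $1,3,4$. They satisfy $c(\alpha)=c(a)$ and $c(\beta)=c(b)$.

If $c(a)<c(b)$, then $\alpha_2<\beta_2$. Keep $z,\lambda,\mu$ fixed. Increase $a_1,a_3$ and decrease $a_4$ by arbitrarily small amounts. Now $\alpha\prec\beta$, so the perturbed vector lies in $X(K^<)$ by Lemma 6(b).

If $c(a)>c(b)$, the opposite perturbation gives $\beta\prec\alpha$ and a vector in $X(K^>)$. ∎

## 4. Encoding systems of inequalities

For reals $u_1<\dots<u_n$ and a triple $I=(i,j,k)$ with $i<j<k$, put
$$\tau_I(u)=\frac{u_j-u_i}{u_k-u_j}.$$
A *ratio system* $S$ is a list of inequalities
$$\tau_{I_t}(u)<\tau_{J_t}(u),\qquad t=1,\dots,m,$$
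in unknowns $u_1<\dots<u_n$.

**Proposition 9.** From $S$ one can construct in polynomial time an ordered graph $G(S)$ with $n+1+24m$ vertices, in which consecutive vertices are adjacent. It has vertices $f_1<\dots<f_n<g$ such that:

(a) in every realization of $G(S)$, the numbers $u_i=1/(x(g)-x(f_i))$ solve $S$;

(b) if $S$ has a solution, then $G(S)$ has a realization.

### The base graph

The graph $G_0$ consists of blocks $F,E^1,\dots,E^m$, in this order.

- $F$ is a path $f_1,\dots,f_n$ followed by a vertex $g$ adjacent to all $f_i$.
- Each $E^t$ is a copy of $Z^-$.
- Any two vertices in different blocks are adjacent.

*Every increasing vector belongs to $X(G_0)$.* To see this, first realize each block separately at the prescribed abscissae. For $F$, put the $f_i$ on a concave parabola and put $g$ high enough. Now add a large multiple of a convex piecewise linear function that has one breakpoint between each two successive blocks and no others. Triples inside one block keep their orientation. In every other triple, the middle point lies below the segment joining the other two. This realizes $G_0$.

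For $I=(i,j,k)$, let $Q^I=(f_i,f_j,f_k,g)$. *In every realization of $G_0$, each $Q^I$ is a positive zigzag.* Indeed, by (1) the chain $f_1,\dots,f_n$ is strictly concave, so $s(f_i,f_j)>s(f_j,f_k)$. Since $f_j$ sees $g$, we also have $s(f_j,f_k)<s(f_k,g)$.

With $u_i=1/(x(g)-x(f_i))$, direct substitution gives
$$c(x(Q^I))=\tau_I(u). \tag{5}$$

### Attaching comparators

We will force $c(x(Q^{I_t}))<c(x(E^t))<c(x(Q^{J_t}))$ for every $t$. For $t=1,\dots,m$, define
$$G_{2t-1}=K^<\bowtie G_{2t-2},\qquad G_{2t}=G_{2t-1}\bowtie K^>,$$
using a new comparator each time and the shuffles given below. Put $G(S)=G_{2m}$.

Write $E=E^t$. Write $Q=Q^{I_t}$ in step $2t-1$ and $Q=Q^{J_t}$ in step $2t$. The shuffle is obtained by inserting the vertices $A,p,B$ of the new comparator into the gaps of the vertex order of the old graph, where the two ends also count as gaps.

| Vertex | Gap used for $K^<$ | Gap used for $K^>$ |
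|---|---|---|
| $A_i$, $i=1,3$ | just before $Q_i$ | just after $Q_i$ |
| $A_i$, $i=2,4$ | just after $Q_i$ | just before $Q_i$ |
| $p$ | just after $g$ | just after $g$ |
| $B_i$, $i=1,3$ | just after $E_i$ | just before $E_i$ |
| $B_i$, $i=2,4$ | just before $E_i$ | just after $E_i$ |

New vertices in the same gap keep their order from the comparator. The resulting shuffle satisfies
$$Q\prec A,\ \ B\prec E\quad\text{for }K^<;\qquad A\prec Q,\ \ E\prec B\quad\text{for }K^>. \tag{6}$$

The construction depends only on $S$ and takes polynomial time. Each step adds ten vertices and keeps consecutive vertices adjacent.

### Proof of Proposition 9(a)

Each $G_k$ is induced by a block of $G(S)$. So a realization of $G(S)$ restricts to a realization of each $G_k$.

Let $v$ be the centre of the join in step $2t-1$. It lies to the left of the positive zigzag $Q=Q^{I_t}$ and of the negative zigzag $E=E^t$, and it sees all their vertices. We obtain
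$$c(x(Q))<c(s_v(Q))<c(s_v(A))<c(s_v(B))<c(s_v(E))<c(x(E)).$$
The first and last inequalities are Lemma 7. The second and fourth follow from Lemma 6(a), (6) and (2). The middle one is Lemma 8(a), applied to the vector $s_v(K^<)$, which lies in $X(K^<)$ by Lemma 6(a).

In step $2t$, the centre lies to the right, the comparator is $K^>$, and the relations in (6) are reversed. So all five inequalities are reversed, and $c(x(Q^{J_t}))>c(x(E^t))$.

By (5), $\tau_{I_t}(u)<\tau_{J_t}(u)$. ∎

### Proof of Proposition 9(b)

Take a solution $u$, translated so that $u_1>0$. Put $x(f_i)=-1/u_i$ and $x(g)=0$. Then (5) holds. Give $E^t$ the abscissae
$$e^t=(t,\ t+\theta_t,\ t+\delta_t,\ t+\tfrac12),\qquad 0<\theta_t<\delta_t<\tfrac12,$$
with parameters chosen as follows.

The value $\rho_{1/2}(e^t)$ does not depend on $\theta_t$, and it tends to infinity as $\delta_t\to0$. Choose $\delta_t$ so that it exceeds both $\rho_{1/2}(x(Q^{I_t}))$ and $\rho_{1/2}(x(Q^{J_t}))$. As $\theta_t$ ranges over $(0,\delta_t)$, the value $c(e^t)$ ranges over $(0,\infty)$. Choose $\theta_t$ so that
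$$\tau_{I_t}(u)<c(e^t)<\tau_{J_t}(u). \tag{7}$$

We now have a vector in $X(G_0)$. We show by induction on $k$ that it extends to a vector in $X(G_k)$.

Suppose it extends to $\xi\in X(G_{k-1})$. Let $K,Q,E$ be the comparator and the quadruples of step $k$. Put $q=x(Q)$ and $e=x(E)$. By (7), we have $c(q)<c(e)$ if $K=K^<$, and $c(q)>c(e)$ if $K=K^>$.

Since $q_4=0$, the value $\rho_z(q)$ tends to infinity as $z\downarrow0$, while $\rho_z(e)$ stays bounded. So $(q,e)$ satisfies (4) with $z_1=1/2$ and some $z_0\in(0,1/2)$.

The entries of $\xi$ cut the real line into open intervals, one for each gap. Perturb $q$ to $a$ and $e$ to $b$, moving each entry into the adjacent interval specified by the table. If the perturbation is small, then (4) and the strict inequality between the cross-ratios still hold.

By Lemma 8(b), some $(a,z,b)$ with $0<z<1/2$ lies in the closure of $X(K)$. The interval just after $g$ is $(0,1)$, so $z$ is also in its prescribed interval. As all these intervals are open, some vector of $X(K)$ has all nine entries in the prescribed intervals.

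This vector and $\xi$ interleave according to the shuffle of step $k$. By Lemma 6(c), $\xi$ extends to a vector in $X(G_k)$. ∎

## 5. Forcing the order and passing to polygons

Let $G$ be an ordered graph on $v_1<\dots<v_N$ in which consecutive vertices are adjacent. Construct an unordered graph $T(G)$ in three steps.

1. Add $v_0$ and $v_{N+1}$, adjacent to each other and to all of $G$.
2. Add $v_{-1}$ adjacent to $v_0$, and $v_{N+2}$ adjacent to $v_{N+1}$.
3. For $-1\le i\le N+1$, add a vertex $d_i$ adjacent to $v_i$ and $v_{i+1}$.

Let $H(G)$ be $T(G)$ with one more vertex $o$, adjacent to all others.

**Lemma 10.** Up to reversal and the automorphisms $v_{-1}\leftrightarrow d_{-1}$ and $d_{N+1}\leftrightarrow v_{N+2}$, the only Hamiltonian path of $T(G)$ is
$$v_{-1},d_{-1},v_0,d_0,v_1,\dots,v_{N+1},d_{N+1},v_{N+2}. \tag{8}$$

*Proof.* The vertex $v_0$ separates $\{v_{-1},d_{-1}\}$ from the rest. The vertex $v_{N+1}$ separates $\{d_{N+1},v_{N+2}\}$ from the rest. So these two pairs form the two ends of any Hamiltonian path. Every other $d_i$ is an inner vertex of the path and has degree two, so both its edges are used. ∎

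**Proposition 11.** The following are equivalent.

(i) $G$ has a realization.

(ii) $T(G)$ is the visibility graph of a terrain.

(iii) $H(G)$ is the visibility graph of a staircase polygon in general position.

(iv) $H(G)$ is the visibility graph of a simple polygon in the open or in the closed convention.

Moreover, up to a rigid motion or reflection, the abscissae of $v_1,\dots,v_N$ in (ii) form a vector in $X(G)$, and so do the slopes of $ov_1,\dots,ov_N$ in (iv).

*Proof.* **(i) ⇒ (ii).** Extend a realization of $G$ by placing $v_0$ and then $v_{N+1}$ sufficiently high. Place $v_{-1}$ and $v_{N+2}$ sufficiently low. Finally, insert all $d_i$ at a common, sufficiently low height. Each $d_i$ sees only its two neighbours and blocks nothing.

**(ii) ⇒ (i).** By Lemma 10 we may assume that the vertex order is (8). Since $v_i$ sees $v_{i+1}$, the vertex $d_i$ lies strictly below their segment. So deleting all $d_i$ does not change visibility among the $v_i$. Restrict to $v_1,\dots,v_N$ and apply Lemma 4.

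**(i) ⇒ (iii).** Take the terrain on $v_{-1},\dots,v_{N+2}$ constructed above, in general position and without the $d_i$. Write $v_i=(x_i,y_i)$, normalized so that $x_{-1}=0$ and $x_{N+2}=1$. Move $v_i$ to
$$(X_i,Y_i)=\frac{(x_i,\,1-x_i)}{1+\varepsilon y_i}.$$
For small $\varepsilon>0$, the $X_i$ increase and the $Y_i$ decrease. In homogeneous coordinates the map is $(1,x,y)\mapsto(1+\varepsilon y,x,1-x)$. It has determinant $-\varepsilon$, so it reverses all orientations.

Put $d_i=(X_{i+1},Y_i)$ and $o=(X_{-1},Y_{N+2})$. Then $o$ followed by (8) is a staircase polygon. Perturb the numbers $X_i,Y_i$ slightly and generically. This gives general position, since each of them is a coordinate of exactly two vertices.

The vertex $o$ sees all others. The closed lower left quadrant of $d_i$ contains no other vertices than $v_i,v_{i+1},o$, and $d_i$ sees exactly these. Finally, $v_j$ sees $v_k$ exactly when all $v_i$ with $j<i<k$ lie above their segment. This happens exactly when they lay below it in the terrain. So the visibility graph is $H(G)$.

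**(iii) ⇒ (iv)** is immediate.

**(iv) ⇒ (i).** Let $P$ be the polygon. Its boundary is a Hamiltonian cycle of $H(G)$. By Lemma 10 we may assume that, counterclockwise, it is $o$ followed by (8). Since $P$ is simply connected, the triangle spanned by three mutually visible vertices lies in $P$.

*The angular order around $o$.* Let $ww'$ be a counterclockwise boundary edge not incident with $o$. The triangle $oww'$ lies in $P$. If it is degenerate, then $w$ and $w'$ lie on one ray from $o$. Otherwise it lies on the inner side of $ww'$, so it is oriented counterclockwise.

The oriented boundaries of these triangles add up to the boundary of $P$. By additivity of winding numbers, the triangles tile $P$. Hence the ray from $o$ turns weakly counterclockwise along (8). It sweeps a sector that contains $P$ and whose angle is the interior angle at $o$, which is less than $2\pi$. The segment $v_0v_{N+1}$ lies in this sector, so the turn from $v_0$ to $v_{N+1}$ is at most $\pi$.

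The turn from $v_i$ to $v_{i+1}$ is strictly positive. Otherwise $d_i$ and its three neighbours $v_i,v_{i+1},o$ would be collinear. This is impossible, because $d_i$ is a corner of a nondegenerate triangle in a triangulation of $P$ and sees the other two corners. Thus the turn from $v_1$ to $v_N$ is less than $\pi$.

*The terrain.* After a rigid motion, $o$ is the origin and $v_1,\dots,v_N$ lie in the half-plane $X>0$, with $Y/X$ strictly increasing. Apply $(X,Y)\mapsto(Y/X,1/X)$. On this half-plane, the map sends segments to segments. It sends rays from $o$ into vertical lines, with points nearer to $o$ mapped higher. So the images of $v_1,\dots,v_N$ form a terrain. We compare visibility for $v_j,v_k$ with $k\ge j+2$.

Suppose $v_j$ sees $v_k$ in $P$, and let $j<i<k$. The segments $v_jv_k$ and $ov_i$ lie in $P$, and their endpoints alternate on the boundary. So they intersect. In the terrain, $v_i$ therefore lies on or below $v_jv_k$. In the open convention it lies strictly below.

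Conversely, suppose that in the terrain all $v_i$ with $j<i<k$ lie on or below $v_jv_k$. In the polygon, the segment $v_jv_k$ then lies in the union of the triangles $ov_iv_{i+1}$ for $j\le i<k$. This union is contained in $P$. If all these $v_i$ lie strictly below, then the relative interior of the segment lies in the interior of the union.

So the terrain has visibility graph $G$ in the corresponding convention. Apply Lemma 4. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

We use the theorem of Mnëv [20] and Shor [23] (see also [19]) that the following problem is ∃ℝ-complete.

> Given an alternating map $\chi$ from the ordered triples of distinct elements of a finite set to $\{+,-\}$, decide whether there are points in the plane whose triples have the orientations $\chi$.

Here $+$ means counterclockwise. We reduce this problem to the solvability of a ratio system.

If $\chi$ is realizable, its elements can be labelled $0,1,\dots,n$ so that $\chi(0,i,j)=+$ for all $1\le i<j\le n$. Indeed, let $0$ be a convex hull vertex and sort the other points around it. We search for such a labelling in polynomial time by trying each element as $0$ and testing whether the resulting tournament is transitive. If there is none, we output the unsolvable system $\tau_{1,2,3}<\tau_{1,2,3}$.

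Otherwise, take $2n$ unknowns $\xi_1<\dots<\xi_n<\eta_1<\dots<\eta_n$. For each increasing triple $I$ in $\{1,\dots,n\}$, require
$$\tau_I(\eta)<\tau_I(\xi)\ \text{ if }\chi(I)=+,\qquad \tau_I(\xi)<\tau_I(\eta)\ \text{ if }\chi(I)=-.$$
This ratio system $S$ says exactly that the points $(\xi_i,\eta_i)$ realize $\chi$ on $\{1,\dots,n\}$.

Given a solution, placing point $0$ high enough realizes all of $\chi$.

Conversely, take a realization of $\chi$. By the choice of labelling, we may assume that $0$ is the origin and that the other points lie in the half-plane $x>0$, with $y/x$ increasing. The map $(x,y)\mapsto(y/x,1/x)$ preserves their orientations and makes their abscissae increase. A vertical shear and a vertical translation then make the ordinates increase and exceed all abscissae. This gives a solution of $S$.

By Propositions 9 and 11, the graph $H=H(G(S))$ has the properties claimed in the theorem. On yes-instances, the polygon and the terrain we constructed follow the order (8). So this order can be supplied with the input. Staircase polygons are orthogonal, monotone and star-shaped, so hardness holds for all the listed classes.

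For membership, a problem lies in ∃ℝ if it has real witnesses that can be verified in polynomial time on a real RAM [9]. Here the witness consists of the coordinates, the boundary order and, where needed, a direction of monotonicity or a point of the kernel. ∎

### Proof of Theorem 2

For $n\ge4$, let $S$ be the system
$$\tau_{1,3,4}<\tau_{1,2,3},\qquad \tau_{2,i,i+1}<\tau_{2,3,i}\quad(4\le i<n).$$
It is solvable: choose $u_4,u_5,\dots$ successively large enough. So $H(G(S))$ is a polygon visibility graph and $T(G(S))$ is a terrain visibility graph. Both have $\Theta(n)$ vertices.

For any solution, put $w_i=(u_i-u_2)/(u_3-u_2)$. The first inequality implies $u_4-u_3>u_3-u_2$, so $w_4>2$. The others say $w_{i+1}>w_i^2$. Therefore
$$0<\tau_{2,3,n}=\frac1{w_n-1}<\frac1{2^{2^{n-4}}-1}.$$

Now take any polygon with visibility graph $H(G(S))$ and vertices in $\{0,\dots,M\}^2$. By Propositions 11 and 9(a) and equation (5), there is a solution for which $\tau_{2,3,n}$ is the cross-ratio of the four lines from $o$ to $f_2,f_3,f_n,g$. Writing $[v,w]=\det(v-o,w-o)$, this cross-ratio is
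$$\frac{[f_2,f_3]\,[f_n,g]}{[f_3,f_n]\,[f_2,g]},$$
an expression unchanged by rigid motions and reflections. Each determinant is a nonzero integer of absolute value at most $M^2$. Hence $\tau_{2,3,n}\ge M^{-4}$, and $M^4>2^{2^{n-4}}-1$.

For a terrain, use the cross-ratio of the four abscissae instead. It is at least $M^{-2}$. ∎

### Proof of Theorem 3

We use two standard facts [8].

- Every MSO-definable language of words is regular.
- Suppose a structure is obtained from a word by taking a fixed number of copies of each position, with its universe and relations defined by fixed first-order formulas. Then every MSO property of the structure is an MSO property of the word.

For $k,l\ge1$, let $S_{k,l}$ be the system in unknowns $u_0<\dots<u_{k+l+1}$ with the $k+l$ inequalities
$$\tau_{0,t,t+1}<\tau_{0,t+1,t+2}\quad(1\le t<k+l),\qquad \tau_{0,k+1,k+l+1}<\tau_{0,1,k+1}.$$
The numbers $\gamma_t=\log\frac{u_{t+1}-u_0}{u_t-u_0}$, for $1\le t\le k+l$, can take arbitrary positive values. We have
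$$\tau_{0,i,j}=\frac1{\exp(\gamma_i+\dots+\gamma_{j-1})-1}.$$
So the system says
$$\gamma_1>\dots>\gamma_{k+l}>0,\qquad \gamma_1+\dots+\gamma_k<\gamma_{k+1}+\dots+\gamma_{k+l}.$$
This is impossible if $k\ge l$. If $k<l$, nearly equal decreasing values satisfy it.

The graphs $T(G(S_{k,l}))$ and $H(G(S_{k,l}))$ arise from the word $0^k1^l$ in the way described in the second fact. Assign to position $t$ the vertex $f_t$, the block $E^t$, the twenty vertices added in steps $2t-1$ and $2t$, and the vertex $d_i$ following each of these in (8). Only a constant number of vertices remain. Assign them to the first position.

By the definition of the join and the table in Section 4, the adjacency and the order of two vertices depend only on:

- their roles, of which there are finitely many;
- comparisons among their positions and the positions $1$, $k+1$, $k+l$, each shifted by a bounded amount.

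These conditions are first-order definable in the word.

If either class of visibility graphs were MSO-definable, with or without the boundary order, then Propositions 9 and 11 would make $\{0^k1^l:1\le k<l\}$ a regular language. By the pumping lemma, it is not regular. ∎
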